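# Chern numbers of surfaces of maximal Albanese dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which pairs $(\chi,K^2)$ occur for minimal surfaces of general type whose Albanese map is generically finite. For $K^2\le 8\chi$ we give the complete answer: a pair with $\chi\ge1$ occurs if and only if $K^2\ge 4\chi$ and, when $\chi\ge 2$, $K^2\neq 4\chi+1$. We also show that every pair with $8\chi<K^2\le 9\chi-304$ occurs. This answers a question of Mendes Lopes and Pardini outside a strip of bounded width along the Bogomolov–Miyaoka–Yau line.

## 1. Introduction

The geography problem asks which pairs of integers $(\chi,K^2)$ are the invariants of a minimal surface of general type. If no further condition is imposed, the work of Persson [Per81] and Chen [Che91] shows that the pairs allowed by the inequalities of Noether and Bogomolov–Miyaoka–Yau all occur, except possibly on finitely many lines. Much less is known for irregular surfaces. Mendes Lopes and Pardini [MP12, §2.3] asked which pairs occur for surfaces of *maximal Albanese dimension*, that is, with generically finite Albanese map.

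Let us call $(\chi,K^2)$ *realized* if it is the pair of invariants of a minimal surface of general type and maximal Albanese dimension. By the Severi inequality, proved by Pardini [Par05], a realized pair satisfies
$$4\chi\le K^2\le 9\chi .$$
The surfaces with $K^2=4\chi$ are described in [BPS16] and [LZ19]. Lower bounds involving the irregularity are proved in [LZ19], [Con22] and [DLL26]; the last paper determines the least $K^2$ for given $p_g$ and $q$.

As for existence, all values $4\le K^2\le 8$ are known to occur when $\chi=1$; see [CH06], [PP13], [Rit18] and [PiP17] for $K^2=5,6,7$. Moreover, the ratios $K^2/\chi$ of realized pairs are dense in $[4,9]$, by a construction of Sommese ([Som84], [MP12, §2.5]). We know of no earlier result that determines the realized pairs in a two-dimensional region.

Our first result solves the problem for surfaces of non-positive index.

**Theorem A** (see Theorem 4.8). *Let $\chi\ge1$ and $K^2\le 8\chi$ be integers. The pair $(\chi,K^2)$ is realized if and only if $K^2\ge4\chi$ and either $\chi=1$ or $K^2\ne4\chi+1$.*

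So there is exactly one gap, the line next to the Severi line. Our second result shows that no further gap appears until one is at bounded distance from the line $K^2=9\chi$.

**Theorem B** (see Theorem 5.4). *Every pair of integers with $8\chi<K^2\le 9\chi-304$ is realized.*

We have not optimized the constant. We do not decide the pairs of positive index with $K^2>9\chi-304$.

The paper is organized as follows. Section 2 recalls how singular points affect the invariants of double covers and of finite quotients.

In Section 3 we establish the gap. Lu and Zuo [LZ19] proved that the Albanese map is composed with an involution if $K^2<\frac92\chi$. For $\chi\ge3$ the gap follows from their theorem and a parity argument. To exclude the pair $(2,9)$, we extend their theorem to the case of equality.

In Section 4 we construct the surfaces of Theorem A. Most of them come, by base change, from two tangent theta divisors on the Jacobian of a bielliptic curve of genus 2. Six lines remain, and we cover them with other double covers, dihedral quotients of products of curves, and quotients of symmetric squares.

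In Section 5 we prove Theorem B. As in [Som84] and [Che91], we apply base change to a fibred ball quotient. We then twist a bounded number of smooth fibres by an automorphism of order 5. The resulting cyclic quotient singularities move the invariants into every residue class.

**Notations and conventions.** We work over $\mathbb C$. The symbol $\equiv$ denotes algebraic equivalence of divisors and numerical equivalence of $\mathbb Q$-divisors, and $e$ denotes the topological Euler number. For a surface, or for a pair $(\chi,K^2)$, we set
$$j=K^2-4\chi,\qquad k=8\chi-K^2,\qquad l=9\chi-K^2 .$$
In particular $j+k=4\chi$.

## 2. Preliminaries

### 2.1. Double covers

Let $Z$ be a smooth projective surface and $D\in|2L|$ a reduced divisor. Let $\pi\colon\widetilde X\to Z$ be the canonical resolution of the associated double cover. Denote by $m_i\ge1$ the integral part of half the multiplicity of the branch divisor at the centre of the $i$-th blow-up. By [BHPV04, III.7 and V.22],
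$$
\begin{aligned}
\chi(\mathcal O_{\widetilde X})&=2\chi(\mathcal O_Z)+\tfrac12L(K_Z+L)-\tfrac12\sum m_i(m_i-1),\\
K_{\widetilde X}^2&=2(K_Z+L)^2-2\sum(m_i-1)^2 .
\end{aligned}\tag{1}
$$
If all $m_i$ equal $1$, then $K_{\widetilde X}=\pi^*(K_Z+L)$.

A singular point of $D$ is *negligible* if all the $m_i$ over it equal $1$. Double points and ordinary triple points are negligible. A *$[3,3]$-point* is a point where $D$ has three smooth branches, any two of which have intersection multiplicity $2$. Imposing non-negligible singularities in order to vary the invariants is Persson's method [Per81].

**Lemma 2.1.** *Let $Y$ be a smooth projective surface with a finite morphism to an abelian variety. Assume that $Y$ has a smooth elliptic fibration, with fibre $F$, over a curve of genus $\beta+1$. Let $D\neq0$ be a reduced divisor, algebraically equivalent to twice a divisor. Assume that the singularities of $D$ are negligible, except for $s$ ordinary quadruple points and $t$ points of type $[3,3]$. Set*
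$$\chi=\tfrac18D^2+\tfrac12\beta\,DF-s-t,\qquad j=2\beta\,DF+2s+3t .$$
*If $\chi\ge1$, the pair with these invariants is realized.*

*Proof.* Since $\operatorname{Pic}^0(Y)$ is divisible, $D\in|2L|$ for some $L$. Moreover $K_Y\equiv2\beta F$ and $\chi(\mathcal O_Y)=0$.

Each of the $s+t$ special points gives exactly one $m_i$ equal to $2$, and no larger one. Over a quadruple point, the exceptional locus of $\widetilde X$ is an elliptic curve. Over a $[3,3]$-point it consists of an elliptic curve and a $(-1)$-curve meeting it transversally once. Contracting these $t$ rational curves, we obtain a surface $X$, which has the stated invariants by (1).

The map $X\to Y$ is generically finite, so $X$ has maximal Albanese dimension. As $Y$ contains no rational curve, the only rational curves on $X$ are the $(-2)$-curves over the negligible singularities. Hence $X$ is minimal. It is of general type because $K_X^2\ge4\chi>0$. ∎

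### 2.2. Cyclic quotient singularities

Let a finite group $G$ act on a smooth projective surface $V$. Assume that only finitely many points have non-trivial stabilizer, and that these stabilizers are cyclic. If $X$ is the minimal resolution of $V/G$, then
$$K_X^2=\frac{K_V^2}{|G|}+\sum_x h_x,\qquad e(X)=\frac{e(V)}{|G|}+\sum_x e_x,\tag{2}$$
where $x$ runs over the singular points of $V/G$.

The corrections are computed from the Hirzebruch–Jung string of $x$. General formulas are given in [Pol10], where $V$ is a product of curves; the computation is local and applies to any $V$. We need the following values.

| type of $x$ | $h_x$ | $e_x$ |
|---|---|---|
| $\frac1n(1,1)$ | $-(n-2)^2/n$ | $2-1/n$ |
| $\frac1n(1,n-1)$ | $0$ | $n-1/n$ |
| $\frac15(1,2)\cong\frac15(1,3)$ | $-2/5$ | $14/5$ |

## 3. The gap above the Severi line

In this section $X$ is a minimal surface of general type and maximal Albanese dimension. We write $a\colon X\to A$ for its Albanese map, and set $\Sigma=a(X)$, $q=\dim A$ and $\chi=\chi(\mathcal O_X)$. We say that $a$ is *composed with an involution* if $\mathbb C(X)$ has a subfield of index $2$ containing $\mathbb C(\Sigma)$.

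**Proposition 3.1.** *If $a$ is composed with an involution, then $j(X)\ne1$.*

*Proof.* Let $Z$ be a smooth minimal model of the subfield of index $2$. It has maximal Albanese dimension, so $K_Z$ is nef, and $j(Z)\ge0$ by [Par05]. With the notation of §2.1, the surface $X$ is obtained from $\widetilde X$ by $c\ge0$ blow-downs. As in [LZ19, §4], formula (1) gives
$$j(X)=2j(Z)+2K_ZL+2\sum(m_i-1)+c .$$
All four terms are non-negative and the first three are even. Assume $j(X)=1$. Then $K_ZD=0$, all $m_i$ equal $1$, and $c=1$.

Let $\Gamma\subset\widetilde X$ be the contracted curve. From $(K_Z+L)\,\pi_*\Gamma=-1$ we see that $\Delta=\pi(\Gamma)$ is a curve with $D\Delta<0$. Hence $\Delta$ is a component of $D$ with $\Delta^2<0$ and $K_Z\Delta=0$, so it is a $(-2)$-curve.

Put $D'=D-\Delta$. The number $D\Delta=-2+D'\Delta$ is even and negative, so $D'$ is disjoint from $\Delta$. Therefore $\pi^*\Delta=2\Gamma$, and
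$$K_{\widetilde X}-\Gamma\equiv\pi^*\bigl(K_Z+\tfrac12D'\bigr).$$
The left side is the pullback of $K_X$. Thus $K_Z+\frac12D'$ is nef, and intersecting with $D'$ gives $D'^2\ge0$.

On the other hand, $Z$ contains a rational curve, so it is not abelian. Since it has maximal Albanese dimension, $K_Z$ is not numerically trivial. As $K_ZD'=0$, the Hodge index theorem gives $D'^2\le0$. We conclude that $4L^2=D^2=-2$, which is absurd. ∎

The next statement is due to Lu and Zuo [LZ19, Theorem 3.1] when the inequality is strict. We use the étale covers of [Par05]. Like [LZ19] and [BPS20], we combine Clifford's theorem with a lower bound for the rank of multiplication maps. The additional point is Step 4, where Castelnuovo's bound rules out equality.

**Proposition 3.2.** *If $K_X^2\le\frac92\chi$, then $a$ is composed with an involution.*

*Proof.* Assume that $K_X^2\le\frac92\chi$ and that $a$ is not composed with an involution.

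*Step 1: étale covers.* For a prime $d$, let $X_d\to X$ be the pullback of multiplication by $d$ on $A$. It is a connected étale cover of degree $N=d^{2q}\ge d^4$, and it comes with a map $a_d\colon X_d\to A$.

We claim that $a_d$ is not composed with an involution if $d$ is large. Let $\widehat X$ be a smooth model of the Galois closure of $\mathbb C(X)/\mathbb C(\Sigma)$. The image of $H_1(\widehat X,\mathbb Z)$ in $H_1(A,\mathbb Z)$ has finite index. If $d$ does not divide this index, the corresponding étale cover of $\widehat X$ is connected. Then $\mathbb C(a_d(X_d))$ and $\mathbb C(\widehat X)$ are linearly disjoint over $\mathbb C(\Sigma)$. By Galois theory, the intermediate fields of $a_d$ correspond to those of $a$, with the same degrees. This proves the claim.

From now on $d\to\infty$, and all constants are independent of $d$. Fix a very ample divisor $H$ on $A$, and set $M=a_d^*H$, $K=K_{X_d}$ and $U=N/d^2$. The pullback of $a^*H$ to $X_d$ is numerically equivalent to $d^2M$. Hence
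$$KM=\alpha U,\qquad M^2=\gamma U/d^2,$$
where $\alpha=K_X\,a^*H>0$ and $\gamma=(a^*H)^2>0$. A general curve $C\in a_d^*|H|$ is smooth and irreducible. Its genus $g$ satisfies $2g-2=KM+M^2$, so $g=O(U)$.

*Step 2: two filtrations.* For $i\ge0$, let $V_i$ be the image of $H^0(K-iM)$ under restriction to $C$, and let $r_i=\dim V_i$. Let $u_i$ be the dimension of the image of $H^0(2K-iM)$. Both sequences are non-increasing, and
$$\sum r_i=p_g(X_d)\ge N\chi,\qquad \sum u_i=h^0(2K)=N(K_X^2+\chi).$$

Let $\nu$ be the last index with $r_\nu>0$, and set $I=\{1,\dots,\nu-1\}$. Since $(K-\nu M)M\ge0$, we have $\nu=O(d^2)=o(N)$. Since $r_i\le g$, it follows that
$$\sum_{i\in I}r_i\ge N\chi-o(N).\tag{3}$$

Choose a blow-up of $X_d$ on which the moving part $P_i$ of $|K-iM|$ is free for all $0\le i\le\nu$. Then $\delta_i=P_iM$ is the degree of the moving part of $V_i$. The divisors $P_{i-1}$ and $P_i+M$ are nef, and their difference is linearly equivalent to an effective divisor. Therefore
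$$P_{i-1}^2\ge(P_i+M)^2\ge P_i^2+2\delta_i .$$
Using also $K^2\ge P_0^2$ and $u_{2i-1}\ge u_{2i}$, we obtain
$$NK_X^2\ge2\sum_{i\in I}\delta_i,\qquad N(K_X^2+\chi)\ge2\sum_{i\in I}u_{2i}.\tag{4}$$

*Step 3: estimates on $C$.* For $i\in I$, let $\varphi_i$ be the map defined by $|K-iM|$. Both $a_d$ and $\varphi_{i+1}$ factor through $\varphi_i$. By Step 1, the degree of $\varphi_i$ onto its image is $1$ or at least $3$. Since $C$ is a general member of $a_d^*|H|$, the restriction of $\varphi_i$ to $C$ has the same degree. Note that $u_{2i}\ge\dim(V_i\cdot V_i)$.

If the degree is at least $3$, then $\delta_i\ge3(r_i-1)$ and $u_{2i}\ge2r_i-1$.

If the degree is $1$, we call the index $i$ *birational*. The series $V_i$ is special, so $\delta_i\ge2r_i-2$ by Clifford's theorem. By the general position theorem [ACGH85, Chapter III], a general hyperplane section of $\varphi_i(C)\subset\mathbb P^{r_i-1}$ imposes at least $2r_i-3$ conditions on quadrics. Hence $u_{2i}\ge3r_i-3$.

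Set $\varepsilon_i=\delta_i+u_{2i}-5r_i+5$. In both cases $\varepsilon_i\ge0$, and for birational indices
$$\varepsilon_i\ge\delta_i-2r_i+2.\tag{5}$$
Adding the inequalities (4) and using (3), we find
$$10N\chi\ge N(2K_X^2+\chi)\ge10N\chi+2\sum_{i\in I}\varepsilon_i-o(N).$$
Therefore
$$\sum_{i\in I}\varepsilon_i=o(N).\tag{6}$$

*Step 4: the contradiction.* Let $R$ be the sum of the $r_i$ over the birational indices. The first inequality in (4) gives $\frac92N\chi\ge6(N\chi-R)-o(N)$, so $R\ge\frac14N\chi-o(N)$.

Recall that $r_i=O(U)$, $\nu=O(d^2)$ and $N=d^2U$. It follows that, for some constant $c>0$, at least $2cd^2$ birational indices satisfy $r_i\ge cU$. These indices form an initial segment of $I$, so at least $cd^2$ of them satisfy $i\ge cd^2$. Fix such an index $i$.

If $\delta_i\ge3r_i-4$, then $\delta_i-2r_i\ge cU-4$.

Otherwise $2r_i-2\le\delta_i\le3r_i-5$. In this range Castelnuovo's bound [ACGH85, Chapter III] reads
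$$g\le(\delta_i-r_i+1)+(\delta_i-2r_i+3).$$
Moreover $\delta_i\le(K-iM)M=2g-2-(i+1)M^2$. Hence
$$3(\delta_i-2r_i)\ge2g-8-\delta_i\ge(i+1)M^2-6\ge c\gamma U-6 .$$

In either case (5) gives $\varepsilon_i\ge c'U$ for large $d$, with a constant $c'>0$. Summing over these indices, we get $\sum\varepsilon_i\ge cc'N$, contrary to (6). ∎

**Corollary 3.3.** *No pair with $\chi\ge2$ and $K^2=4\chi+1$ is realized.*

*Proof.* For $\chi\ge2$ we have $4\chi+1\le\frac92\chi$. Apply Propositions 3.2 and 3.1. ∎

## 4. Surfaces of non-positive index

### 4.1. Double covers of elliptic bundles

**Proposition 4.1.** *Every pair with $\chi\ge1$, $0\le j\le4\chi$ and $j$ divisible by $4$ is realized.*

*Proof.* Put $\beta=j/4$ and $Y=E\times B$, where $E$ is elliptic and $B$ has genus $\beta+1$. Apply Lemma 2.1 to the union of two curves $\{x\}\times B$ and $2(\chi-\beta)$ curves $E\times\{\tau\}$. ∎

The following is our main construction.

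**Proposition 4.2.** *Let $s\in\{0,1\}$, $t\ge0$, $\beta\ge s$ and $N\ge\max\{2,\,t+2s\}$ be integers. Let $w\in\{0,1\}$ have the parity of $t$. Then the pair with*
$$\chi=N+w-s+2\beta,\qquad j=8\beta+2s+3t$$
*is realized.*

*Proof.* Let $\Gamma$ be a curve of genus $2$ with a double cover $\Gamma\to E$ of an elliptic curve, ramified at $P_1$ and $P_2$. Let $A$ be the Jacobian of $\Gamma$ and $p\colon A\to E$ the norm map. The fibres of $p$ are connected, because the cover is ramified. Consider the theta divisors
$$\Theta_i=\{[x-P_i]\mid x\in\Gamma\},\qquad i=1,2 .$$
They are distinct, since no non-trivial translation preserves a theta divisor.

Each $\Theta_i$ has degree $2$ over $E$ and is ramified at the origin of $A$. So it is simply tangent there to the fibre $F_0=p^{-1}(0)$. In particular $\Theta_1$ and $\Theta_2$ are tangent to each other. Since $\Theta_1\Theta_2=2$, they meet only at the origin, with multiplicity $2$. In local coordinates $(x,\tau)$ with $p=\tau$, they have equations
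$$\tau=c_ix^2+O(x^3),\qquad c_1c_2(c_1-c_2)\ne0 .$$
Thus $\Theta_1+\Theta_2$ has a tacnode and $\Theta_1+\Theta_2+F_0$ has a $[3,3]$-point. After the substitution $\tau=\tau'^2$, the curve $\Theta_1+\Theta_2$ has an ordinary quadruple point.

Choose a connected cover $\varphi\colon B\to E$ of degree $N$ with $2\beta$ simple branch points. For the monodromy, send one generator of $\pi_1(E)$ to an $N$-cycle, the other to the identity, and the loops around the branch points to one fixed transposition. The curve $B$ has genus $\beta+1$. We take the branch points general, except that one of them is $0$ when $s=1$. Then $\varphi^{-1}(0)$ contains $N-2s\ge t$ unramified points.

On $Y=A\times_EB$, let $D$ be the sum of the pullback of $\Theta_1+\Theta_2$, the fibres over $t$ of these unramified points, and $w$ general fibres. Since $\Theta_1\equiv\Theta_2$ and $t+w$ is even, the class of $D$ is divisible by $2$. We have $DF=4$ and $D^2=8(N+t+w)$. The singularities of $D$ are $s$ ordinary quadruple points, $t$ points of type $[3,3]$, and double points. Now apply Lemma 2.1. ∎

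**Corollary 4.3.** *Let $\chi\ge1$ and $j,k\ge0$. If $j\notin\{1,2,5,7\}$ and $k\notin\{1,3,5\}$, the pair is realized.*

*Proof.* By Proposition 4.1 we may assume that $j$ is not divisible by $4$. Choose $(s,t,w)$ according to the table below, and define
$$\beta=\frac{j-2s-3t}{8},\qquad N=\chi-2\beta-w+s .$$

| $j\bmod 8$ | $(s,t,w)$ | least $j$ | least $k$ | $k$ in terms of $N$ | least $N$ |
|---|---|---|---|---|---|
| 1 | $(0,3,1)$ | 9 | 7 | $4N-5$ | 3 |
| 2 | $(1,0,0)$ | 10 | 2 | $4N-6$ | 2 |
| 3 | $(0,1,1)$ | 3 | 9 | $4N+1$ | 2 |
| 5 | $(1,1,1)$ | 13 | 7 | $4N-5$ | 3 |
| 6 | $(0,2,0)$ | 6 | 2 | $4N-6$ | 2 |
| 7 | $(0,5,1)$ | 15 | 9 | $4N-11$ | 5 |

The third and fourth columns follow from the hypotheses and from $j+k=4\chi$. The third column gives $\beta\ge s$, and the last gives $N\ge\max\{2,t+2s\}$. Hence Proposition 4.2 applies. ∎

For the small values of $j$ we use graphs of endomorphisms. Let $E$ be an elliptic curve, and fibre $E\times E$, with coordinates $(x,\tau)$, by the second projection. For $\alpha\in\operatorname{End}(E)$ put $G_\alpha=\{x=\alpha\tau\}$. Up to a common factor, the classes of $G_\alpha$ and $F$ correspond to the Hermitian forms $|x-\alpha\tau|^2$ and $|\tau|^2$. Therefore
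$$
\begin{gathered}
G_\alpha F=1,\qquad G_\alpha G_{\alpha'}=|\alpha-\alpha'|^2,\\
G_0+G_{\alpha+\alpha'}\equiv G_\alpha+G_{\alpha'}+2\operatorname{Re}(\alpha\overline{\alpha'})\,F .
\end{gathered}\tag{7}
$$

**Proposition 4.4.** *Every pair with $\chi\ge1$ and $j=2$ is realized.*

*Proof.* For $E=\mathbb C/\mathbb Z[i]$ take $D=G_0+G_1+G_i+G_{1+i}$.

For $E=\mathbb C/\mathbb Z[\zeta]$, where $\zeta=\exp(\pi i/3)$, take $D=G_0+G_1+G_\zeta+F_0+G'$. Here $F_0$ is the fibre over $0$ and $G'$ is a general translate of $G_{1+\zeta}$.

By (7), both classes are divisible by $2$, and $D^2$ equals $16$ and $24$ respectively. In both cases $D$ has an ordinary quadruple point at the origin. Its other singularities are nodes, because two components through the origin with intersection number $1$ meet nowhere else.

Lemma 2.1 gives $j=2$, with $\chi=1$ and $\chi=2$ respectively. Adding $2m$ general fibres to $D$ raises $\chi$ by $2m$ and does not change $j$. ∎

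For $\chi=1$, covers branched along a curve with one quadruple point are studied in [PP13].

**Proposition 4.5.** *For all $m,\beta\ge0$, the pairs with the following values of $(\chi,j)$ are realized:*

*(i) $(4+2m+2\beta,\ 5+8\beta)$ and $(3+2m+2\beta,\ 7+8\beta)$;*

*(ii) $(7+2m,\ 5)$ and $(6+2m,\ 7)$.*

*Proof.* Let $\eta$ be a point of order $2$ on an elliptic curve $E$, and let $z$ be a function on $E$ with divisor $2(\eta)-2(0)$. Let $B$ be a curve of genus $\beta+1$ with a double cover $B\to\mathbb P^1$, and let $\tau_0,\tau_1,\tau_2$ be three of its ramification points. There is a function $f$ on $B$ with divisor $2(\tau_1)+2(\tau_2)-4(\tau_0)$. We multiply $f$ by a general constant, so that $0$ and $\infty$ are the only common branch values of $z$ and $f$.

On $Y=E\times B$ write $H_x=\{x\}\times B$ and $F_\tau=E\times\{\tau\}$, and let
$$R=\{z(x)=f(\tau)\}\equiv2H+4F .$$
The curve $R$ has exactly three singular points. At $(0,\tau_0)$ it has local equation $x^2=\tau^4$. At $(\eta,\tau_1)$ and $(\eta,\tau_2)$ it has local equation $x^2=\tau^2$. In particular $R$ meets $H_0$ only at $(0,\tau_0)$, where $R+H_0$ has a $[3,3]$-point. Set
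$$D=R+H_0+Z+F_{\tau_1}+F'+(2m\text{ general fibres}),$$
where $F'$ is either a general fibre or $F_{\tau_2}$, and the section $Z$ is chosen as follows.

In case (i) take $Z=H_\eta$. Then $D\equiv4H+(6+2m)F$, so $D^2/8=6+2m$.

In case (ii) take $B=E$, let the $\tau_i$ be $2$-torsion points, and take $Z=\{x=2\tau+\eta\}$. By (7), the class of $H_0+Z$ is divisible by $2$, hence so is that of $D$. Since $ZH=4$, $ZF=1$ and $Z^2=0$, we find $D^2/8=9+2m$.

In both cases $Z$ avoids $(0,\tau_0)$ and passes through the two nodes of $R$. It is transversal there to both branches; in case (ii) this holds because the constant in $f$ is general. Hence $D$ has an ordinary quadruple point at $(\eta,\tau_1)$. At $(\eta,\tau_2)$ it has an ordinary triple point if $F'$ is general, and an ordinary quadruple point if $F'=F_{\tau_2}$.

Apart from these two points and the $[3,3]$-point, $D$ has only double points. Lemma 2.1, with $(s,t)=(1,1)$ or $(2,1)$, gives the four families. ∎

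### 4.2. Quotients of products of curves

**Proposition 4.6.** *Let $n\ge3$ be odd and $1\le v\le m$. The pair with*
$$\chi=\tfrac12(n-1)m,\qquad k=nv$$
*is realized.*

*Proof.* Let $G=\langle\rho,\sigma\mid\rho^n=\sigma^2=(\sigma\rho)^2=1\rangle$, and choose $i$ with $2i\equiv v\pmod n$. Since $[\sigma,\rho^i]=\rho^{-2i}$, we have
$$\rho^{v}\,\sigma^{2(m-v)}\,[\sigma,\rho^i]=1 .$$
By the Riemann existence theorem, there is a connected $G$-cover $C_{m,v}$ of an elliptic curve with local monodromy $\rho$ at $v$ points and $\sigma$ at $2(m-v)$ points. Its genus is $nm-v+1$.

Let $G$ act diagonally on $V=C_{1,1}\times C_{m,v}$. The reflections act freely on $C_{1,1}$. The non-trivial rotations fix exactly two points of $C_{1,1}$. These are exchanged by the reflections, so $\rho$ acts at them with inverse rotation constants. Therefore $V/G$ has $v$ points of type $\frac1n(1,1)$, $v$ points of type $\frac1n(1,n-1)$, and no other singularities.

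We have $K_V^2=2e(V)=8(n-1)(nm-v)$. By (2), the minimal resolution $X$ of $V/G$ satisfies
$$K_X^2=4(n-1)m-nv,\qquad e(X)=2(n-1)m+nv .$$
Noether's formula gives the stated invariants.

The surface $V/G$ is finite over a product of two elliptic curves. Hence $X$ has maximal Albanese dimension, and its only rational curves lie in the Hirzebruch–Jung strings. So $X$ is minimal, and it is of general type because $K_X^2>0$. ∎

For $n=3$ and $m=v=1$ this is the isotrivial surface with $p_g=q=2$ and $K^2=5$ of [Pen11]. The next construction extends the surfaces with $\chi=1$ and $K^2=7$ that were found by Cancian and Frapporti and are described in [PiP17].

**Proposition 4.7.** *Every pair with $\chi\ge1$ and $k=1$ is realized.*

*Proof.* Put $n=2\chi+1$, and let $C\to\Gamma$ be a connected étale $\mathbb Z_n$-cover of a curve of genus $2$. Then $g(C)=n+1$. An automorphism of odd order of a hyperelliptic curve has a fixed point, since it preserves some fibre of the hyperelliptic map. So $C$ is not hyperelliptic.

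Consequently the symmetric square $C^{(2)}$ embeds in the Jacobian of $C$ and contains no rational curve. Its invariants are $K^2=n(4n-5)$ and $\chi(\mathcal O)=n(n-1)/2$; see [MP12, §2.4].

The group $\mathbb Z_n$ acts freely on $C^{(2)}$. Indeed, if $\gamma$ fixes $x+y$, then $\gamma^2$ fixes $x$, and so $\gamma=1$. Thus $X=C^{(2)}/\mathbb Z_n$ is smooth and minimal, with
$$\chi(\mathcal O_X)=\tfrac12(n-1)=\chi,\qquad K_X^2=4n-5=8\chi-1 .$$
It dominates $\Gamma^{(2)}$, which is birational to an abelian surface. ∎

### 4.3. The complete list

**Theorem 4.8.** *Let $\chi\ge1$ and $K^2\le8\chi$. The pair $(\chi,K^2)$ is realized if and only if $K^2\ge4\chi$ and either $\chi=1$ or $K^2\neq4\chi+1$.*

*Proof.* The conditions are necessary by [Par05] and Corollary 3.3. For sufficiency, note that the pair $(1,5)$ has $k=3$. By Corollary 4.3, it remains to treat the following six lines.

- $k=1$. Use Proposition 4.7.
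- $k=3$. Use Proposition 4.6 with $(n,m,v)=(3,\chi,1)$.
- $k=5$, so that $\chi\ge2$. If $\chi$ is even, use Proposition 4.6 with $(n,m,v)=(5,\chi/2,1)$. If $\chi$ is odd, use the second family of Proposition 4.5(i) with $m=0$.
- $j=2$. Use Proposition 4.4.
- $j=5$, so that $\chi\ge2$. Proposition 4.5 covers all cases except $\chi=2,3,5$. These follow from Proposition 4.6 with $(n,m,v)=(3,2,1)$, $(7,1,1)$ and $(3,5,5)$ respectively.
- $j=7$, so that $\chi\ge2$. Proposition 4.5 covers all cases except $\chi=2,4$. The first has $k=1$. The second follows from Proposition 4.6 with $(n,m,v)=(3,4,3)$. ∎

## 5. Surfaces of positive index

### 5.1. A fibred ball quotient

We start from one of the $\mathbb Z_5^2$-covers of the quintic del Pezzo surface considered in [Ish83] and [BC08]. These are quotients of a surface of Hirzebruch [Hir83]. We verify the properties that we need.

Let $W$ be the blow-up of $\mathbb P^1\times\mathbb P^1$, with coordinates $(x,t)$, at the points $(i,i)$ for $i=0,1,\infty$. Denote the exceptional curves by $E_i$. Let $\pi\colon S\to W$ be the normalization of $W$ in the extension
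$$v^5=x(x-1),\qquad y^5=(x-t)\,t\,(t-1).$$
Let $C$ be the curve of genus $2$ defined by the first equation. Let $\sigma$ be the automorphism $y\mapsto\xi y$ of $S$, where $\xi=\exp(2\pi i/5)$.

**Lemma 5.1.** *The surface $S$ has the following properties.*

*(i) It is smooth, $K_S$ is ample, $K_S^2=45$ and $e(S)=15$.*

*(ii) The fibres of $t\colon S\to\mathbb P^1$ over $0,1,\infty$ are divisible by $5$. The other fibres are smooth of genus $16$.*

*(iii) On each smooth fibre, $\sigma$ has exactly five fixed points, and it acts on the tangent line at each of them by $\xi$. The map $(x,v)$ identifies the quotient of the fibre with $C$.*

*Proof.* The orders of vanishing of $(v^5,y^5)$ along the ten lines of $W$ are as follows.

| line | orders |
|---|---|
| $x=0$ or $x=1$ | $(1,0)$ |
| $x=\infty$ | $(-2,-1)$ |
| $t=0$, $t=1$ or $x=t$ | $(0,1)$ |
| $t=\infty$ | $(0,-3)$ |
| $E_0$ or $E_1$ | $(1,2)$ |
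| $E_\infty$ | $(-2,-3)$ |

The curve $E_i$ meets the lines $x=i$, $t=i$ and $x=t$. The line $x=i$ meets the line $t=i'$ for $i\ne i'$. There are no other intersections. At each of these $15$ points, the two vectors are independent modulo $5$. Hence $S$ is smooth, and $\pi$ has degree $25$ and ramification index $5$ along each line.

The sum of the ten lines lies in $|-2K_W|$, so $K_S\equiv-\frac35\pi^*K_W$. This class is ample and has square $45$. The complement of the lines has Euler number $2$, and each line contains three of the intersection points. Thus
$$e(S)=25\cdot2+5\cdot10\cdot(-1)+15=15 .$$

The fibres of $W$ over $t=0,1,\infty$ are unions of branch lines, so their pullbacks are divisible by $5$. For any other value of $t$, the fibre of $S$ is the cyclic cover of $C$ given by $y^5=\mathrm{const}\cdot(x-t)$. On $C$ the function $x-t$ has five simple zeros and one pole of order $5$. So this cover is branched exactly at the five zeros, and $y$ is a local coordinate above each of them. This proves (ii) and (iii). ∎

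### 5.2. Base changes and twists

**Lemma 5.2.** *Let $N\ge5$ and $u\ge4$. There is a connected cover $B\to\mathbb P^1$ of degree $N$, with $g(B)\ge2$, such that the normalization $X_0$ of $S\times_{\mathbb P^1}B$ is smooth, has ample canonical class, and satisfies*
$$\chi(\mathcal O_{X_0})=5N+15u,\qquad l(X_0)=15u .$$

*Proof.* Write $N=5r+r'$ with $0\le r'\le4$. Compose a connected étale cover of $C$ of degree $r$ with $x\colon C\to\mathbb P^1$. The monodromies at $0,1,\infty$ are products of $r$ disjoint $5$-cycles, and they act transitively on $5r$ letters.

Add $r'$ letters fixed by these three permutations. Then add $u$ pairs of new branch points, giving the two points of each pair the same transposition as monodromy. Since $u\ge r'$, we can choose the transpositions so that the action on all $N$ letters is transitive. The resulting curve $B$ satisfies $2g(B)-2=2r+2(u-r')>0$.

Over $0,1,\infty$ all local degrees are $1$ or $5$. By Lemma 5.1(ii), the map $X_0\to S$ is étale along the corresponding fibres. It is therefore ramified only along $2u$ smooth fibres, with index $2$. So $X_0$ is smooth, and $K_{X_0}$ is the pullback of $K_S$ plus $2u$ fibres, which is ample.

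A smooth fibre has canonical degree $30$ and Euler number $-30$. Hence $K_{X_0}^2=45N+120u$ and $e(X_0)=15N+60u$, and Noether's formula gives the result. ∎

**Proposition 5.3.** *Let $N\ge5$ and $u\ge4$. Let $n_1,\dots,n_4\ge0$ be integers, not all zero, with $\sum a\,n_a\equiv0\pmod5$. Then the pair with*
$$
\begin{aligned}
\chi&=5N+15u+6n_1+7(n_2+n_3)+8n_4,\\
l&=15u+15n_1+17(n_2+n_3)+24n_4
\end{aligned}
$$
*is realized.*

*Proof.* Take $X_0\to B$ as in Lemma 5.2, and choose $n=\sum n_a$ general points of $B$. By the congruence and the divisibility of $\operatorname{Pic}^0(B)$, there is a function $h$ on $B$ with the following orders modulo $5$: order $a$ at $n_a$ of the chosen points, for each $a$, and order $0$ at all other points.

Let $\widetilde B\to B$ be the cover $w^5=h$, with automorphism $\rho\colon w\mapsto\xi w$. The surface $V=X_0\times_B\widetilde B$ is smooth, with
$$K_V^2=5K_{X_0}^2+240n,\qquad e(V)=5e(X_0)+120n .$$
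Let $X$ be the minimal resolution of $V/\langle(\sigma,\rho)\rangle$.

By Lemma 5.1(iii), the automorphism $(\sigma,\rho)$ has five fixed points over each chosen point, and no others. If $h$ has order $a$ modulo $5$ at that point, then $(\sigma,\rho)^a$ has eigenvalues $\xi^a$ and $\xi$ at each of the five fixed points. So they give singularities of type $\frac15(1,a)$. By (2), each chosen point changes the invariants of $X_0$ by the following amounts.

| $a$ | $K^2$ | $e$ | $\chi$ | $l$ |
|---|---|---|---|---|
| $1$ | $48-9=39$ | $24+9=33$ | $6$ | $15$ |
| $2,3$ | $48-2=46$ | $24+14=38$ | $7$ | $17$ |
| $4$ | $48$ | $24+24=48$ | $8$ | $24$ |

Hence $X$ has the stated invariants. The functions $x$ and $v$ are invariant under $\sigma$, so $X$ dominates $C\times B$. It is therefore of general type and of maximal Albanese dimension.

Finally, any rational curve on $X$ lies in a fibre over $B$. Away from the chosen points, $X$ is isomorphic to $X_0$ locally over $B$, so these fibres contain no $(-1)$-curve. The fibre over a chosen point is supported on a copy of $C$ and five Hirzebruch–Jung strings. Thus $X$ is minimal. ∎

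**Theorem 5.4.** *Every pair of integers with $8\chi<K^2\le9\chi-304$ is realized.*

*Proof.* The hypothesis says that $\chi>l\ge304$. Choose successively $M\in\{4,5,6\}$ and $n_4,n_1,n_3\in\{0,\dots,4\}$ such that
$$
\begin{aligned}
17M&\equiv l&&\pmod3,\\
17M+24n_4&\equiv l&&\pmod5,\\
6n_1+7M+8n_4&\equiv\chi&&\pmod5,\\
n_1+2M+n_3+4n_4&\equiv0&&\pmod5 .
\end{aligned}
$$
Put $n_2=M-n_3\ge0$. The last congruence says that $\sum a\,n_a\equiv0\pmod5$. Set
$$\chi_0=6n_1+7M+8n_4,\qquad l_0=15n_1+17M+24n_4 .$$

We have $l_0\equiv l\pmod{15}$ and $l_0\le60+102+96=258$. So $u=(l-l_0)/15$ is an integer with $u\ge46/15$, that is, $u\ge4$.

Moreover $N=(\chi-\chi_0-15u)/5$ is an integer, and
$$5N=(\chi-l)+(l_0-\chi_0)>10M\ge40 .$$
Proposition 5.3 now realizes the given pair. ∎

Theorems A and B leave open only the pairs with $K^2>8\chi$ and $0\le l\le303$.

**Problem 5.5.** Are all but finitely many of these pairs realized, or is there a second gap near the Bogomolov–Miyaoka–Yau line?
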